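\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{Finite fronts and homogenization for the Porous Medium Equation with reaction in periodic and random media}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the free boundary of $u_t=\Delta u^m+h(x,u)$, $m>1$, in any dimension, for heterogeneous monostable reactions that need not be of KPP type. For periodic media we prove that in each direction there is exactly one front with a free boundary, up to a time shift. It is a pulsating wave, and it attracts monotone planar data both in shape and in support. For random media with finite range of dependence we prove that on large scales the free boundary moves with a deterministic normal velocity. The error at scale $n$ is $O(n^{3/4}(\log n)^{1/4})$, simultaneously for all initial sets. The main tool is a family of barriers obtained by changing the height and the clock of a solution.
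\end{abstract}

\noindent 2020 \textit{Mathematics Subject Classification.} 35K57, 35K65, 35B27, 35C07, 35R35.

\noindent\textit{Keywords and phrases.} Porous medium equation, pulsating front, free boundary, stochastic homogenization.

\section{Introduction and main results}

This paper describes the advance of the free boundary in the Cauchy problem
\begin{equation}\label{eq:main}
u_t=\Delta u^m+h(x,u)\quad\text{in }\R^N\times\R_+,\qquad u(\cdot,0)=u_0,\quad 0\le u_0\le1,
\end{equation}
with $m>1$ and $N\ge1$. Given $\mu,\Lambda>0$, we take the reaction in the class $\mathcal H$ of functions on $\R^N\times[0,1]$ such that
\begin{equation}\label{eq:h}
\begin{gathered}
h(x,0)=h(x,1)=0,\qquad h(x,u)\ge\mu u(1-u),\\
|h_u|\le\Lambda,\qquad h_u\text{ is $\Lambda$-Lipschitz in }(x,u).
\end{gathered}
\end{equation}
In particular $h_u(x,0)\ge\mu$ and $h_u(x,1)\le-\mu$. The model case is $h=r(x)u(1-u)$, a population that avoids crowding~\cite{GM} in a habitat of variable quality. We assume neither concavity nor the KPP condition.

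When $h$ does not depend on $x$, propagation is governed by the unique travelling wave that vanishes on a half-line. Convergence to it was proved in dimension one by Bir\'o~\cite{Biro} for power reactions and by G\'arriz~\cite{Garriz} for general ones. Radial solutions are treated in~\cite{DQZ,DGQ}. For periodic $h$ and $N=1$, Lou~\cite{Lou} and Lou and Lu~\cite{LouLu} constructed a periodic wave with a free boundary, and the second paper proves convergence to it. They allow more types of reaction than we do, but their construction counts intersections of solutions, which is possible only on the line. To our knowledge, for $N\ge2$ both the existence of such waves and the existence of a speed of propagation, in periodic or in random media, have remained open. We settle these questions for the class~\eqref{eq:h}.

All solutions below take values in $[0,1]$. A solution is \emph{eternal} if it is defined for all $t\in\R$. An eternal solution $V$ is a \emph{finite front} in the direction $e\in\mathbb S^{N-1}$ if, for some function $X:\R\to\R$,
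\begin{equation}\label{eq:front}
V(x,t)=0\ \text{ if }x\cdot e\ge X(t),\qquad V(x,t)\to1\ \text{ uniformly as }x\cdot e-X(t)\to-\infty.
\end{equation}
No speed, monotonicity or periodicity is prescribed. Our first result says that all of them are forced.

\begin{Theorem}\label{thm:front}
Let $h\in\mathcal H$ be $\Z^N$-periodic in $x$. For each $e\in\mathbb S^{N-1}$ there is a finite front $U_e$ in the direction $e$, and any other one is a time translate of it. Moreover, $U_e<1$, $\partial_tU_e>0$ where $U_e>0$, and
\begin{equation}\label{eq:puls}
U_e\Big(x+k,\,t+\frac{k\cdot e}{c^*(e)}\Big)=U_e(x,t)\quad\text{for all }k\in\Z^N,
\end{equation}
where $c^*:\mathbb S^{N-1}\to(0,\infty)$ is Lipschitz.
\end{Theorem}

This front attracts planar data, with a single shift even if $e$ is irrational.

\begin{Theorem}\label{thm:conv}
Let $h$ be as in Theorem~\ref{thm:front}. Let $u_0(x)=v_0(x\cdot e)$, where $v_0\not\equiv0$ is nonincreasing and vanishes on a half-line. There is $\tau\in\R$ such that
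$$
\lim_{t\to\infty}\sup_{x\in\R^N}|u(x,t)-U_e(x,t+\tau)|=0
$$
and, for each $\eps>0$ and all large $t$,
$$
\{U_e(\cdot,t+\tau-\eps)>0\}\subset\{u(\cdot,t)>0\}\subset\{U_e(\cdot,t+\tau+\eps)>0\}.
$$
\end{Theorem}

Both theorems are proved in Section~\ref{sec:periodic}.

We turn to random media. With locally uniform convergence, $\mathcal H$ is a compact metric space. For closed $Z\subset\R^N$, let $\mathcal F(Z)$ be the $\sigma$-algebra of Borel events that depend only on the restriction of $h$ to $Z\times[0,1]$. A \emph{random medium} will be a Borel probability $\Prob$ on $\mathcal H$ that is invariant under translations by $\Z^N$ and has a finite range of dependence $\ell$. That is, $\mathcal F(Z)$ and $\mathcal F(Z')$ are independent whenever $\operatorname{dist}(Z,Z')\ge\ell$. A Dirac mass at a periodic reaction is an example.

For a nonempty set $S\subset\R^N$ we write $d_S=\operatorname{dist}(\cdot,S)$ and $S_r=\{d_S\le r\}$. We say that $u_0$ is \emph{$\varrho$-adapted} to $S$ if
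$$
u_0=0\ \text{ outside }S_\varrho,\qquad\int_{B_\varrho(y)}u_0\ge1/\varrho\quad\text{for all }y\in S.
$$
Given a positive Lipschitz function $c^*$ on the sphere, put $H(q)=|q|c^*(q/|q|)$, $H(0)=0$. Let $\overline T_S$ be the largest viscosity subsolution of $H(\nabla w)=1$ in $\R^N$ with $w\le0$ on $S$. It is the arrival time of an interface that starts from $S$ and has normal velocity $c^*(e)$ where its outer normal is $e$.

\begin{Theorem}\label{thm:random}
For each random medium there are a deterministic Lipschitz function $c^*:\mathbb S^{N-1}\to(0,\infty)$ and $\gamma>0$ with the following property. Given $b\ge1$ and $n\ge2$, there is an event of probability at least $1-n^{-b}$ on which
$$
u(x,t)=0\ \text{ if }0<t\le\overline T_S(x)-\mathcal E_n,\qquad u(x,t)\ge1-e^{-\gamma(t-\overline T_S(x)-\mathcal E_n)}\ \text{ if }t>0,
$$
for all sets $S$, all data $\varrho$-adapted to $S$, and all $x$ with $|x|\le n$ and $d_S(x)\le n$. Here
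$$
\mathcal E_n=Cn^{3/4}(\log n)^{1/4},\qquad C=C(m,N,\mu,\Lambda,\ell,b,\varrho).
$$
For half-spaces $S$ one can take $\mathcal E_n=C\sqrt{n\log n}$. In a periodic medium these errors improve to $Cn^{2/3}$ and $C$ respectively, and $c^*$ is the speed in~\eqref{eq:puls}.
\end{Theorem}

This yields a formula of Freidlin--G\"artner type and a homogenization result.

\begin{Corollary}\label{cor}
In a random medium the following holds almost surely.
\begin{itemize}
\item[\rm(i)] Let $\mathcal W=\{x:x\cdot e\le c^*(e)\text{ for all }e\}$. If $u_0$ is compactly supported and $\int u_0>0$, then for large $t$
$$
(t-\mathcal E_t)\mathcal W\subset\{u(\cdot,t)\ge1/2\}\subset\{u(\cdot,t)>0\}\subset(t+\mathcal E_t)\mathcal W.
$$
\item[\rm(ii)] Let $u_0$ be continuous and compactly supported, with $G=\{u_0>0\}\ne\emptyset$. Let $u^\eps$ solve $u_t=\eps\Delta u^m+\eps^{-1}h(x/\eps,u)$ with datum $u_0$. As $\eps\to0$, $u^\eps\to1$ locally uniformly in $\{t>\overline T_G(x)\}$, and $u^\eps$ eventually vanishes on each compact subset of $\{0<t<\overline T_G(x)\}$.
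\end{itemize}
\end{Corollary}

These two results are proved in Section~\ref{sec:general}, after half-spaces are studied in Section~\ref{sec:half}. We do not claim that the exponents are optimal.

Our starting point is the barrier $f(t)V(x-g(t))$ of G\'arriz~\cite{Garriz}, which develops an idea of~\cite{Biro}. Thanks to the homogeneity of $\Delta u^m$, it converts an error in height into a bounded displacement without destroying the free boundary. We have no wave $V$ to begin with, so in Section~\ref{sec:barriers} we apply the construction to a solution that increases in time, and displace it in time. Truncated at height 1, the barrier shows that any change of the medium behind the free boundary alters all later arrival times by a bounded amount. This rests on a bound for the width of the front, proved in Section~\ref{sec:width}, which exploits the slowness of thin tails as the non-degeneracy lemmas of~\cite{DQZ,Garriz} do. The route to Theorem~\ref{thm:conv} through eternal solutions is also taken from those two papers.

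Much more is known for $m=1$. For pulsating fronts, spreading and homogenization in periodic media see~\cite{AG,BH1,GF,Weinberger}, and for random KPP reactions see~\cite{LS}. The KPP theory linearizes at $u=0$, where our diffusion vanishes. Closer to us are the results for random ignition reactions in dimensions $N\le3$ by Lin and Zlato\v s~\cite{LZ} and Zhang and Zlato\v s~\cite{ZZ1}, with an algebraic rate for convex initial sets in~\cite{ZZ2}. Their restriction on $N$ arises because fronts may have unbounded width when $N\ge4$~\cite{Zlatos}; we will see that this does not happen for~\eqref{eq:main}. From~\cite{Zlatos} we borrow the use of lower bounds on $u_t$ for increasing solutions. The martingale argument and the approximate additivity in Section~\ref{sec:half} follow the strategy of Armstrong and Cardaliaguet~\cite{AC} and of~\cite{ZZ1}, which has its roots in first-passage percolation~\cite{Kesten}.

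\section{A bound for the width of the front}\label{sec:width}

In this section and the next, $h\in\mathcal H$ is arbitrary. Constants depend only on $m,N,\mu,\Lambda$, and later on $\ell$, unless we indicate otherwise. We set $h(x,u)=h_u(x,1)(u-1)$ for $u>1$ and $\mathcal Lu=u_t-\Delta u^m-h(x,u)$.

We first recall some standard facts; see~\cite{Sacks,Vazquez}. Problem~\eqref{eq:main} has a unique bounded weak solution, with $u\in C([0,\infty);L^1_{\rm loc})$ and $\nabla u^m\in L^2_{\rm loc}$. It is the limit of the positive classical solutions with data $\max\{u_0,1/n\}$. A nonnegative weak solution of $u_t-\Delta u^m=F$ in $B_2\times(-1,0]$ has a H\"older modulus in $B_{3/2}\times[-1/2,0]$ that depends only on bounds for $u$ and $F$~\cite{DiB,PV}. Hence solutions are uniformly equicontinuous for $t\ge1$, and locally uniform limits of solutions are solutions. Where $u>0$ the equation is locally uniformly parabolic, so Schauder estimates and the strong maximum principle apply.

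Every sub- or supersolution below either is a solution or has its time derivative in $L^1_{\rm loc}$. For a subsolution $u$ and a supersolution $v$ we have Kato's inequality
\begin{equation}\label{eq:kato}
\partial_t(u-v)_+\le\Delta(u^m-v^m)_++\big(h(x,u)-h(x,v)\big)1_{\{u>v\}}
\end{equation}
in distributions. It follows by testing with a smoothed $1_{\{u^m>v^m\}}$, after approximating solutions by positive ones. Let $\langle x\rangle=\sqrt{1+|x|^2}$ and $\psi_\beta=e^{-\beta\langle x\rangle}$, so that
$$
|\nabla\psi_\beta|\le\beta\psi_\beta,\qquad-N\beta\psi_\beta\le\Delta\psi_\beta\le\beta^2\psi_\beta.
$$
For $u\le1$ and any $y$, \eqref{eq:kato} gives
\begin{equation}\label{eq:L1}
\int(u-v)_+(x,t)\psi_1(x-y)\,dx\le e^{Ct}\int(u-v)_+(x,0)\psi_1(x-y)\,dx,
\end{equation}
which contains the comparison principle. The same computation with two reactions, together with equicontinuity, shows that $u(x,t)$ is continuous in $h$. Finally, the pressure $p=\frac m{m-1}u^{m-1}$ satisfies
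\begin{equation}\label{eq:pressure}
p_t=(m-1)p\big(\Delta p+h(x,u)/u\big)+|\nabla p|^2\quad\text{where }u>0.
\end{equation}

Fix $a=a(m,N,\mu)>0$ so small that $2Na\le\mu/4$ and that $p\le a$ implies $u\le1/2$. For $0<b(t)\le a$ consider the bump with pressure
\begin{equation}\label{eq:bump}
p=\big(b(t)-a|x-y(t)|^2\big)_+.
\end{equation}
Where $p>0$, the right-hand side of~\eqref{eq:pressure} is at least
$$
(m-1)\mu p/4+4a^2|x-y|^2\ge2\sigma b,\qquad 2\sigma:=\min\{(m-1)\mu/4,\,4a\}.
$$
Since the corresponding $u^m$ is $C^1$, the bump is a subsolution if $b'+2a|y'|\le2\sigma b$. Taking $b$ and $y$ constant, we see that the positivity set of a solution never shrinks.

\begin{Lemma}\label{lem:spread}
There is $\gamma\in(0,1]$ such that, if $u(\cdot,t_0)\ge\eta>0$ in $B_\eta(x_0)$, then
$$
1-u(x,t)\le C_\eta\,e^{|x-x_0|-\gamma(t-t_0)}\quad\text{for all }x,t.
$$
\end{Lemma}

\begin{proof}
Put a small bump centred at $x_0$ below $u(\cdot,t_0)$ and let it grow by $b'=2\sigma b$. After a time depending on $\eta$ we have $b=a$. Take this time and the point $x_0$ as origin. Moving the bump with all velocities $|y'|\le\sigma$, we get $u\ge\theta$ in the cone $|x|\le\sigma t$, where $\theta$ is the density with pressure $a$. In this cone $z=1-u^m$ satisfies
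$$
z_t\le mu^{m-1}\Delta z-\nu_0z,\qquad\nu_0=\mu\theta^m.
$$
Let $t>0$, $R=\sigma t/4$, $|x|\le R$ and $m\beta^2=\nu_0$. The cylinder $B_R(x)\times[t/2,t]$ lies in the cone, and there the maximum principle gives
$$
z(y,s)\le e^{-\nu_0(s-t/2)}+\sum_{i=1}^N\frac{\cosh(\beta(y_i-x_i))}{\cosh(\beta R/\sqrt N)}.
$$
Thus $1-u\le z\le Ce^{-\gamma t}$ for $|x|\le\gamma t$ if $\gamma$ is small. For $|x|>\gamma t$ the claim is trivial.
\end{proof}

Next we check that small solutions travel slowly.

\begin{Lemma}\label{lem:slow}
There is a function $\tau(\eta)>0$, with $\tau(\eta)\to\infty$ as $\eta\to0$, such that the following holds for all $r>0$. If $u(\cdot,t_0)=0$ in $B_r(x_0)$, $p\le\eta r^2$ in $B_r(x_0)\times[t_0,t_1]$ and $t_1-t_0\le\tau(\eta)$, then $u(x_0,t_1)=0$.
\end{Lemma}

\begin{proof}
Solve $\lambda'=(2N(m-1)+4)\lambda^2+(m-1)\Lambda\lambda$ with $\lambda(0)=4\eta$, and let $\tau(\eta)$ be half the blow-up time. By~\eqref{eq:pressure}, the function $v$ with pressure $\lambda(t-t_0)|x-x_0|^2$ is a supersolution. In $B_r(x_0)$, the function $(u-v)_+$ vanishes for $t=t_0$ and for $|x-x_0|\ge r/2$. Integrating~\eqref{eq:kato} over the ball we get $u\le v$.
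\end{proof}

Iterating with $r=1$ we obtain finite speed of propagation: in a time $t$ the positivity set advances a distance at most $C(1+t)$.

We now attach a solution to each nonempty set $S$. Let $\phi$ have pressure $a(1-|x|^2)_+$ and put $\phi_S=\sup_{y\in S}\phi(\cdot-y)$. Then $\phi_S\le1/2$, and $\phi_S=0$ outside $S_1$. For $y\in S$ we have $\Delta\phi^m(\cdot-y)\ge-2Na\phi_S$. Taking the supremum, $\Delta\phi_S^m\ge-2Na\phi_S\ge-h(x,\phi_S)$. Hence the solution $u_S$ with datum $\phi_S$ is nondecreasing in time. Its \emph{arrival time} is
$$
T_S(x)=T_S(x;h)=\inf\{t\ge0:u_S(x,t)>0\}.
$$
It vanishes on $S$, does not increase when $S$ grows, and is upper semicontinuous in $(x,h)$.

\begin{Proposition}\label{prop:width}
For all $S$, $x,y\in\R^N$ and $t\ge0$,
\begin{equation}\label{eq:width}
1-u_S(x,t)\le Ce^{|x-y|-\gamma(t-T_S(y))}.
\end{equation}
Consequently,
\begin{equation}\label{eq:lip}
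|T_S(x)-T_S(y)|\le C(1+|x-y|),\qquad d_S/C-C\le T_S\le C(1+d_S).
\end{equation}
\end{Proposition}

\begin{proof}
Fix $\eta$ with $\tau(\eta)\ge1/\gamma$. Let $y_0=y$, $t_0>T_S(y)$ and $t_j=t_0-j/\gamma$. Suppose that $u_S(y_j,t_j)>0$, that $t_j\ge1/\gamma$, and that $p(\cdot,t_j)\le\eta$ in $B_1(y_j)$. The last bound also holds at earlier times, so Lemma~\ref{lem:slow} provides $y_{j+1}\in B_1(y_j)$ with $u_S(y_{j+1},t_{j+1})>0$.

Let $j$ be the index at which this process stops. If $t_j\ge1/\gamma$, then $p(z,t_j)>\eta$ for some $z\in B_1(y_j)$, and by equicontinuity Lemma~\ref{lem:spread} applies at $(z,t_j)$. If $t_j<1/\gamma$, finite speed gives $z\in S$ with $|z-y_j|\le C$, and the lemma applies at $(z,0)$. In both cases
$$
1-u_S(x,t)\le Ce^{|x-y_j|-\gamma(t-t_j)}\le Ce^{|x-y|-\gamma(t-t_0)},
$$
since $|y_j-y|\le j=\gamma(t_0-t_j)$. Letting $t_0\downarrow T_S(y)$ proves~\eqref{eq:width}. This implies the upper bounds in~\eqref{eq:lip}, and finite speed gives the lower one.
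\end{proof}

\begin{Lemma}\label{lem:ut}
For each $\delta>0$ there are $\kappa,t_\delta>0$, independent of $S$ and $h$, such that $\partial_tu_S\ge\kappa$ wherever $\delta\le u_S\le1-\delta$ and $t\ge t_\delta$.
\end{Lemma}

\begin{proof}
Otherwise there are $h_n$, $S_n$ and points $(x_n,t_n)$ with $t_n\to\infty$ at which $u_{S_n}\in[\delta,1-\delta]$ and $\partial_tu_{S_n}\to0$. Move these points to the origin. A subsequence converges to a nondecreasing eternal solution $U$, for some reaction in $\mathcal H$, with $U(0,0)\ge\delta$ and $U_t(0,0)=0$. In $\{U>0\}$ the function $z=U_t\ge0$ is a weak solution of
$$
z_t=\operatorname{div}(d\nabla z+z\nabla d)+h_uz,\qquad d=mU^{m-1}.
$$
By the strong maximum principle, $U(0,t)=U(0,0)$ for all $t<0$. But~\eqref{eq:width} gives $t_n-T_{S_n}(x_n)\le C_\delta$, so $U(0,t)=0$ for $t<-C_\delta$.
\end{proof}

\section{Sub- and supersolutions made from a solution}\label{sec:barriers}

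We look for barriers of the form $f(t)u(x,g(t))$, with $f\to1$. At intermediate heights the error caused by $f$ is paid for by the change of clock. Near $u=1$ it has a good sign because this state is stable. Near $u=0$ it also has a good sign, although this state is unstable, because there $mh-uh_u\approx(m-1)h_u(x,0)u$. This is where $m>1$ is decisive.

\begin{Lemma}\label{lem:barrier}
There are $\delta_0>0$ and $\nu\in(0,\gamma]$ with the following property. Let $u$ be a solution that, for $t\ge s$, is nondecreasing in time and satisfies $u_t\ge\kappa>0$ wherever $\delta_0\le u\le1-\delta_0$. There are $K,\eps_0\in(0,\infty)$, depending on $\kappa$, such that
$$
w(x,t)=f(t)u(x,g(t)),\qquad f=1+\eps e^{-\nu t},\qquad g=s+t+\frac{K\eps}\nu(1-e^{-\nu t}),
$$
is, for $t>0$, a supersolution if $0<\eps\le\eps_0$ and a subsolution if $-\eps_0\le\eps<0$.
\end{Lemma}

\begin{proof}
Since $u$ is continuous, monotone in time and classical where positive, $u_t\in L^1_{\rm loc}$. Using $\Delta w^m=f^m(u_t-h(x,u))$, $f'=-\nu(f-1)$ and $g'=1+K(f-1)$, we find
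\begin{equation}\label{eq:Lw}
\frac{\mathcal Lw}{f-1}=-\nu u+f\Big(K-\frac{f^{m-1}-1}{f-1}\Big)u_t+Q,\qquad Q=\frac{f^mh(x,u)-h(x,fu)}{f-1}.
\end{equation}
We must show that this is nonnegative. Require $\eps_0\le\delta_0<1/2$ and $m(1-\eps_0)^{m-1}\ge(m+1)/2$. By the mean value theorem, for some $\theta$ between $1$ and $f$,
$$
Q=m\theta^{m-1}h(x,u)-uh_u(x,\theta u)\ge\tfrac{m+1}2h(x,u)-uh_u(x,\theta u).
$$
Hence $Q\ge-\Lambda$ everywhere, and
$$
Q\ge\big(\tfrac{m-1}2\mu-C\delta_0\big)u\ \text{ if }u\le\delta_0,\qquad Q\ge(\mu-2\Lambda\delta_0)u\ \text{ if }u\ge1-\delta_0.
$$
Fix $\delta_0$ and $\nu$ so small that $Q\ge\nu u$ in these two ranges. Then take $K$ so large that the coefficient of $u_t$ in~\eqref{eq:Lw} exceeds $(\Lambda+\nu)/\kappa$, which covers the remaining range. Finally, reduce $\eps_0$ so that $K\eps_0<1$, which makes $g$ increasing.
\end{proof}

The barrier lets us forget both the solution and the medium in the invaded region.

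\begin{Lemma}\label{lem:forget}
Let $\tilde h\in\mathcal H$ agree with $h$ for $x\notin S_r$. Let $v$ be a solution for $\tilde h$ whose datum vanishes outside $S_r$. Then $v(x,t)=0$ for $0<t\le T_S(x;h)-C(1+r)$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:ut} we may apply Lemma~\ref{lem:barrier} to $u_S$, with $\eps=\eps_0$ and $s=C(1+r)\ge t_{\delta_0}$. For $C$ large, \eqref{eq:width} with $y\in S$ gives $1-u_S(x,g(t))\le\frac12\eps_0e^{-\nu t}$ on $S_r$. So $w\ge1$ on $S_r$ for all $t\ge0$.

The function $\bar w=\min\{1,w\}$ is a supersolution for $h$, because $1$ is a solution and $w$ is classical near the level $1$. Moreover $\tilde h(x,\bar w)=h(x,\bar w)$ everywhere, since both vanish on $S_r$. Hence $\bar w$ is a supersolution for $\tilde h$, and $v\le\bar w$. To conclude, note that $g(t)\le t+C(1+r)$.
\end{proof}

\begin{Proposition}\label{prop:T}
Arrival times have the following properties.
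\begin{itemize}
\item[\rm(a)] If $S'\subset S_r$ and $\tilde h=h$ outside $S_r$, then $T_S(\cdot;h)\le T_{S'}(\cdot;\tilde h)+C(1+r)$.
\item[\rm(b)] If $s\ge0$ and $\{u_S(\cdot,s)>0\}\subset E\subset\{T_S\le s\}_r$, then $|T_E-(T_S-s)_+|\le C(1+r)$.
\item[\rm(c)] There is $L\ge1$ such that, if $S\cap B_R(x)\subset S'$ and $R\ge L(1+\min\{d_S(x),d_{S'}(x)\})$, then $T_{S'}(x)\le T_S(x)+C$.
\item[\rm(d)] If $u_0$ is $\varrho$-adapted to $S$, then $u(x,t)=0$ for $0<t\le T_S(x)-C_\varrho$, and $1-u(x,t)\le C_\varrho e^{-\gamma(t-T_S(x))}$ for all $t>0$.
\end{itemize}
\end{Proposition}

\begin{proof}
(a) Apply Lemma~\ref{lem:forget}, with $r+1$ in place of $r$, to $v=u_{S'}(\cdot;\tilde h)$.

(b) By~\eqref{eq:width}, $u_S(\cdot,s+C(1+r))\ge1/2$ on $E_1$, so this function lies above $\phi_E$. Hence $T_S\le s+C(1+r)+T_E$. Lemma~\ref{lem:forget} for the set $E$ and $v=u_S(\cdot,s+\cdot)$ gives $T_E\le(T_S-s)_++C$.

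(c) Let $d$ be the smaller of the two distances. We may assume $T_S(x)\le T_{S'}(x)$, and then $T_S(x)\le C(1+d)$. At a time $t=T_S(x)+C$ we have $u_S\ge1/2$ in $B_1(x)$. Since $\phi_S\le\phi_{S'}$ in $B_{R-1}(x)$, \eqref{eq:L1} gives
$$
\int_{B_1(x)}(u_S-u_{S'})_+(\cdot,t)\le Ce^{C(1+d)-R/2}<\tfrac12|B_1|
$$
for $L$ large. Thus $u_{S'}(\cdot,t)$ is positive somewhere in $B_1(x)$, and we conclude by~\eqref{eq:lip}.

(d) The first claim is Lemma~\ref{lem:forget}. Let $y\in S$. Since $h\ge0$ and $u^m\le u$,
$$
\int u(x,1)\psi_1(x-y)\,dx\ge e^{-N}\int u_0(x)\psi_1(x-y)\,dx\ge1/C_\varrho.
$$
So $u(\cdot,1)\ge1/C_\varrho$ at some point within distance $C_\varrho$ of $y$. By equicontinuity and Lemma~\ref{lem:spread}, $u(\cdot,t_\varrho)\ge\phi_S$ for some $t_\varrho\le C_\varrho$. Comparison and~\eqref{eq:width} finish the proof.
\end{proof}

\section{Propagation from a half-space}\label{sec:half}

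From now on the medium is random, which includes the periodic case. We first show that arrival times are close to their means, and then that for half-spaces the means are almost linear.

\subsection{Fluctuations}

\begin{Lemma}\label{lem:conc}
For all $S$, $x$ and $\lambda>0$,
$$
\Prob\big(|T_S(x)-\E T_S(x)|\ge\lambda\big)\le2\exp\Big(-\frac{\lambda^2}{C(1+d_S(x))}\Big).
$$
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:T}(c), intersecting $S$ with a large ball changes $X=T_S(x)$ by at most $C$. So we may assume that $S$ is bounded. We reveal the medium as the solution discovers it.

For integers $n\ge0$, let $G_n$ be the union of the cubes $k+[0,1]^N$, $k\in\Z^N$, that meet $\{u_S(\cdot,n)>0\}$. Then $G_0$ is deterministic and $G_n\subset G_{n+1}\subset(G_n)_C$. Let $Z$ range over the finite unions of such cubes. If $G_n(h)=Z$ and $\tilde h=h$ on $Z$, then up to time $n$ the function $u_S(\cdot;h)$ also solves the problem for $\tilde h$. By uniqueness the two solutions agree up to that time. In particular $\{G_n=Z\}\in\mathcal F(Z)$. Therefore
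$$
\mathcal G_n=\big\{B:\ B\cap\{G_n=Z\}\in\mathcal F(Z)\text{ for all }Z\big\}
$$
is a $\sigma$-algebra for which $G_n$ and $\min\{X,n\}$ are measurable. Splitting according to the value of $G_n\subset G_{n+1}$ shows that $\mathcal G_n\subset\mathcal G_{n+1}$.

Now erase the medium near $Z$: put
$$
h^Z=\chi h+(1-\chi)\mu u(1-u),\qquad\chi=\min\{1,(d_Z-\ell)_+\},\qquad Y_Z=T_Z(x;h^Z).
$$
The reaction $h^Z$ satisfies~\eqref{eq:h} with $4\Lambda$ in place of $\Lambda$, and $Y_Z$ is independent of $\mathcal F(Z)$. Hence $\E[Y_{G_n}|\mathcal G_n]=\Phi(G_n)$, where $\Phi(Z)=\E Y_Z$.

By Proposition~\ref{prop:T}(a), $|Y_Z-T_Z(x;h)|\le C$, and $|\Phi(Z)-\Phi(Z')|\le C$ whenever $Z\subset Z'\subset Z_C$. By part~(b), $|T_{G_n}(x)-(X-n)_+|\le C$. Thus the martingale $M_n=\E[X|\mathcal G_n]$ satisfies
$$
|M_n-\min\{X,n\}-\Phi(G_n)|\le C.
$$
It follows that $|M_0-\E X|\le C$ and $|M_{n+1}-M_n|\le C$. By~\eqref{eq:lip}, $M_n=X$ for $n\ge C(1+d_S(x))$. Azuma's inequality gives the result.
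\end{proof}

\subsection{The speed}

Let $\Pi_{e,z}=\{y:(y-z)\cdot e\le0\}$ and $T_{e,z}=T_{\Pi_{e,z}}$. We have
\begin{equation}\label{eq:tilt}
|T_{e,z}(x)-T_{e',z'}(x')|\le C\big(1+|x-x'|+|z-z'|+|x-z||e-e'|\big).
\end{equation}
Indeed, changes of $x$ and $z$ are covered by~\eqref{eq:lip} and Proposition~\ref{prop:T}(a). For a change of $e$, let $R=L(1+|x-z|)$. The set $\Pi_{e,z}\cap B_R(x)$ lies within distance $2R|e-e'|$ of $\Pi_{e',z}$, so parts~(c) and~(a) apply.

\begin{Proposition}\label{prop:half}
There is a Lipschitz function $c^*:\mathbb S^{N-1}\to[1/C,C]$ such that, for $b\ge1$ and $n\ge2$, with probability at least $1-n^{-b}$,
\begin{equation}\label{eq:half}
\Big|T_{e,z}(x)-\frac{((x-z)\cdot e)_+}{c^*(e)}\Big|\le C_b\sqrt{(1+|x-z|)\log n}
\end{equation}
for all $e$ and all $|x|,|z|\le n$. In a periodic medium the left-hand side is at most $C$ for all $e,x,z$.
\end{Proposition}

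\begin{proof}
Fix $e$, and write $T=T_{e,0}$ and $A(r)=\E T(re)$ for $r\in\R$. Stationarity and~\eqref{eq:tilt} give the first of the inequalities
\begin{equation}\label{eq:A}
|\E T_{e,z}(x)-A((x-z)\cdot e)|\le C,\qquad A(r)\le A(r')+C\quad\text{if }r\le r'.
\end{equation}
The second follows from the first, since $T_{e,(r'-r)e}\le T$.

\emph{Step 1.} Let $r,s\ge1$ and $d=r+s$. We claim that
\begin{equation}\label{eq:add}
|A(r+s)-A(r)-A(s)|\le C\lambda,
\end{equation}
where $\lambda=C_1\sqrt{d\log d}$ with $C_1$ large, and $\lambda=C_1$ in the periodic case.

Let $x=de$ and $R=L(1+d)$. Apply Lemma~\ref{lem:conc} at lattice points and use~\eqref{eq:lip} and~\eqref{eq:A}. With probability at least $1-1/d$ we get $|T(y)-A(y\cdot e)|\le\lambda$ for all $y\in B_R(x)$. In the periodic case this always holds, by~\eqref{eq:A}. Put $t^\pm=A(r)\pm3\lambda$ and $E^\pm=\{T\le t^\pm\}$. On this event, \eqref{eq:A} yields
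$$
E^-\cap B_R(x)\subset\Pi_{e,re},\qquad\Pi_{e,re}\cap B_R(x)\subset E^+.
$$
By Proposition~\ref{prop:T}(b) and~(c),
$$
T(x)\le t^++T_{E^+}(x)+C\le t^++T_{e,re}(x)+C.
$$
If $t^-\ge0$, then, since $x\notin E^-$, we also get $T_{e,re}(x)\le T_{E^-}(x)+C\le T(x)-t^-+C$. If $t^-<0$ the resulting inequality is trivial. Hence $|T(x)-A(r)-T_{e,re}(x)|\le C\lambda$ on the event. Outside it this quantity is at most $Cd$. Taking expectations proves~\eqref{eq:add}.

\emph{Step 2.} By~\eqref{eq:add} with $r=s$, the limit $\bar A(r)=\lim_j2^{-j}A(2^jr)$ exists for all $r>0$. Summing the errors, for $r\ge1$ we have $|A(r)-\bar A(r)|\le C\sqrt{r\log(2r)}$, and $|A(r)-\bar A(r)|\le C$ in the periodic case. By~\eqref{eq:add} again, $\bar A$ is additive. Being nonnegative, it is linear. By~\eqref{eq:lip} we can write $\bar A(r)=r/c^*(e)$ with $1/C\le c^*\le C$, and by~\eqref{eq:tilt} the function $1/c^*$ is Lipschitz. With~\eqref{eq:A}, this settles the periodic case.

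In general, apply Lemma~\ref{lem:conc} to the at most $Cn^{3N}$ triples formed by lattice points $|x|,|z|\le n+\sqrt N$ and directions in a $1/n$-net of the sphere. For $C_b$ large, a union bound gives~\eqref{eq:half} for these triples, and~\eqref{eq:tilt} extends it to the rest.
\end{proof}

\section{Convergence to a finite front. Periodic media}\label{sec:periodic}

In this section $h$ is periodic and $e$ is fixed. Constants may also depend on the solutions involved. We write $c=c^*(e)$, $\xi=x\cdot e-ct$ and
$$
V^\tau(x,t)=V(x,t+\tau),\qquad\Theta_kV(x,t)=V(x+k,t+k\cdot e/c),\quad k\in\Z^N.
$$
These operations commute and preserve the equation, and $\Theta_k$ leaves $\xi$ unchanged.

If $u_0$ is adapted to some $\Pi_{e,z}$, Propositions~\ref{prop:T}(d) and~\ref{prop:half} give
\begin{equation}\label{eq:trap}
u=0\ \text{ for }\xi\ge C,\qquad1-u\le C\big(e^{-\gamma t}+e^{\gamma\xi/c}\big).
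\end{equation}
Hence, if $k_n\cdot e\to\infty$, a subsequence of $\Theta_{k_n}u$ converges locally uniformly to a finite front.

\subsection{Eternal solutions}

Let $V$ satisfy~\eqref{eq:front}. Then $V(\cdot,s)$ is $\varrho$-adapted to $\{x\cdot e\le X(s)-\varrho\}$, with $\varrho$ independent of $s$. The same two propositions give $|X(t)-X(s)-c(t-s)|\le C$ whenever $t-s$ is large. Comparing the times $t$ and $0$ with a much earlier time $s$, we see that $X(t)-ct$ is bounded. So every finite front satisfies
\begin{equation}\label{eq:front2}
V=0\ \text{ for }\xi\ge C,\qquad V\to1\ \text{ uniformly as }\xi\to-\infty.
\end{equation}

We will compare fronts by sliding in time, as is done for $m=1$ in~\cite{BH1,BH2}. The new difficulty is that two fronts could touch only at their free boundaries. The next lemma excludes this.

\begin{Lemma}\label{lem:mp}
There is $\delta\in(0,1/2)$ with the following property. Let $V,W$ be finite fronts such that, at each point where $V>W$, either $V<\delta$ or $W>1-\delta$. Then $V\le W$.
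\end{Lemma}

\begin{proof}
Let $\lambda=(\Lambda+2)/c$. Choose $\delta$ such that $m\delta^{m-1}(\lambda+1)^2\le1$ and $h_u\le-\mu/2$ for $u\ge1-\delta$. The function $(V-W)_+$ vanishes on $\{\delta<V<1-\delta\}$. So~\eqref{eq:kato} holds separately for $D_0=(V-W)_+1_{\{V<1/2\}}$ and $D_1=(V-W)_+1_{\{V>1/2\}}$:
$$
\partial_tD_0\le\Delta(d_0D_0)+\Lambda D_0,\qquad\partial_tD_1\le\Delta(d_1D_1)-\tfrac\mu2D_1,
$$
with $0\le d_0\le m\delta^{m-1}$ and $0\le d_1\le m$.

The weight $\Psi=e^{\lambda\xi}\psi_1$ satisfies $\Psi_t=-\lambda c\Psi$ and $\Delta\Psi\le(\lambda+1)^2\Psi$. Since $D_0=0$ for $\xi\ge C$, the integral $I_0(t)=\int D_0\Psi$ is bounded, and $I_0'\le(-\lambda c+1+\Lambda)I_0=-I_0$. If $m\beta^2=\mu/4$, then $I_1(t)=\int D_1\psi_\beta$ is bounded and $I_1'\le-\mu I_1/4$. These inequalities hold for all $t\in\R$, so $I_0=I_1=0$.
\end{proof}

\begin{Lemma}\label{lem:strong}
If $V\le W$ are finite fronts and $V(x_0,t_0)=W(x_0,t_0)>0$, then $V\equiv W$.
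\end{Lemma}

\begin{proof}
We first show that $\{W(\cdot,s)>0\}$ is connected for each $s$. One of its components contains a half-space $\Pi_{e,z}$. On any other component $O$, $x\cdot e$ is bounded below, so $W=0$ on $O$ at very early times. Also $W=0$ on $\partial O\times(-\infty,s]$, because positivity sets do not shrink. The function $v=\eps e^{\Lambda(t-s)}$ is a supersolution, and $(W-v)_+$ vanishes near $\partial O$ for $t\le s$. Hence the argument for~\eqref{eq:L1} applies to $(W-v)_+1_O$, and gives $W(\cdot,s)\le\eps$ in $O$. As $\eps>0$ is arbitrary, there is no such $O$.

The set $\{V(\cdot,t_0)=W(\cdot,t_0)>0\}$ is relatively closed in $\{W(\cdot,t_0)>0\}$, and it is open by the strong maximum principle. Thus $V(\cdot,t_0)\equiv W(\cdot,t_0)$, and $V=W$ afterwards by uniqueness. Given $t_1<t_0$, choose $x$ with $V(x,\cdot)>0$ on $[t_1,t_0]$. The strong maximum principle gives $V(x,t_1)=W(x,t_1)$, and we repeat the argument at time $t_1$.
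\end{proof}

\begin{Lemma}\label{lem:slide}
Given finite fronts $V,W$, there are $\tau\in\R$ and $k_n\in\Z^N$ such that $V\le W^\tau$, and $\Theta_{k_n}V$ and $\Theta_{k_n}W^\tau$ converge locally uniformly to the same finite front.
\end{Lemma}

\begin{proof}
For large $\tau$, \eqref{eq:front2} gives $W^\tau>1-\delta$ wherever $V>0$, so $V\le W^\tau$ by Lemma~\ref{lem:mp}. This inequality fails for very negative $\tau$. Let $\tau$ be the least value for which it holds. By Lemma~\ref{lem:mp} there are points $(x_n,t_n)$ at which
$$
V>W^{\tau-1/n},\qquad V\ge\delta,\qquad W^{\tau-1/n}\le1-\delta.
$$
In particular $x_n\cdot e-ct_n$ is bounded. Let $k_n$ be a lattice point nearest to $x_n$. Along a subsequence the points $(x_n-k_n,t_n-k_n\cdot e/c)$ converge, and $\Theta_{k_n}V$ and $\Theta_{k_n}W^\tau$ converge to ordered finite fronts. These have the same positive value at the limit point, so Lemma~\ref{lem:strong} applies.
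\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:front}]
Let $U_e$ be a finite front obtained from $u_{\Pi_{e,0}}$ as explained after~\eqref{eq:trap}. The strong maximum principle gives $U_e<1$. By Lemma~\ref{lem:ut} and Schauder estimates, $\partial_tU_e$ has a positive lower bound on each set $\{\delta\le U_e\le1-\delta\}$.

Let $V$ be any finite front and $k\in\Z^N$. Apply Lemma~\ref{lem:slide} with $W=\Theta_kV$. The common limit satisfies $V_\infty=\Theta_kV_\infty^\tau$, hence $V_\infty=\Theta_{jk}V_\infty^{j\tau}$ for all $j\in\Z$. If $\tau\ne0$, letting $j\tau\to-\infty$ gives $V_\infty\equiv0$ by~\eqref{eq:front2}, which is false. So $V\le\Theta_kV$ for all $k$. Using $-k$ as well, we get $V=\Theta_kV$. This proves~\eqref{eq:puls}. Finally, apply Lemma~\ref{lem:slide} with $W=U_e$. Both sequences are now constant, so $V=U_e^\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}}

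To place barriers we need to know that the free boundary of $U=U_e$ never stops. Without reaction this property goes back to Caffarelli and Friedman~\cite{CF}.

\begin{Lemma}\label{lem:strict}
If $t>t_0$, then $U(\cdot,t)>U(\cdot,t_0)$ on the closure of $\{U(\cdot,t_0)>0\}$.
\end{Lemma}

\begin{proof}
It suffices to show that $U(x_0,t)>0$ at each boundary point $x_0$ of this set. Let $M(r)$ be the maximum of the pressure $p(\cdot,t_0)$ on $\overline B_r(x_0)$. It also bounds the pressure there at earlier times.

Suppose that $M(r)\le\eta r^2$ for some $\eta$ and all $r$. If $U(\cdot,s)=0$ in $B_r(x_0)$ and $s<t_0$, Lemma~\ref{lem:slow} gives $U=0$ in $B_{r/2}(x_0)$ at time $\min\{s+\tau(4\eta),t_0\}$. Starting at a very early time, after finitely many steps we find that $U(\cdot,t_0)$ vanishes near $x_0$, a contradiction.

So $M(r)/r^2$ is unbounded. Let $r_n$ maximize it over $r\ge1/n$ and put $M_n=M(r_n)$. Then $r_n^2/M_n\to0$ and $M(2r_n)\le4M_n$. The function $V_n$ with pressure
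$$
p_n(y,s)=p(x_0+r_ny,\,t_0+r_n^2s/M_n)/M_n
$$
satisfies $0\le\partial_sV_n-\Delta V_n^m\le V_n$ for large $n$. Moreover $p_n\le4$ in $B_2\times(-\infty,0]$, and $p_n(\cdot,0)=1$ at some point of $\overline B_1$. By the H\"older estimate, $p_n(\cdot,0)\ge1/2$ on a ball of fixed radius around that point. Comparison with a Barenblatt solution of $v_s=\Delta v^m$ gives $V_n(0,s_0)>0$, with $s_0$ independent of $n$. Thus $U(x_0,t_0+s_0r_n^2/M_n)>0$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The datum is adapted to a half-space. By~\eqref{eq:trap} and Theorem~\ref{thm:front} there are $k_n$ with $k_n\cdot e\to\infty$ such that $u_n=\Theta_{k_n}u$ converges locally uniformly to some $V=U_e^\tau$. Fix a small $\eps>0$.

\emph{Step 1.} On each compact set $Z$, for large $n$,
\begin{equation}\label{eq:local}
V(\cdot,-\eps)\le u_n(\cdot,0)\le V(\cdot,\eps).
\end{equation}
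The first inequality follows from Lemma~\ref{lem:strict} and uniform convergence. So does the second at the points of $Z$ within a small distance $r$ of the support of $V(\cdot,0)$. For the other points $x\in Z$ we have $V=0$ in $B_r(x)\times(-\infty,0]$. By~\eqref{eq:trap} there is $t_1<0$ such that $u_n(\cdot,t_1)=0$ on $Z_r$ for all large $n$. Also $u_n\to0$ in $B_r(x)\times[t_1,0]$, uniformly in these $x$. Lemma~\ref{lem:slow} gives $u_n(x,0)=0$.

\emph{Step 2.} We extend~\eqref{eq:local} to a slab $|x\cdot e|\le M$. Since $v_0$ is nonincreasing, comparison gives $u_n(y+k,0)\le u_n(y+k',0)$ for lattice vectors with $k\cdot e\ge k'\cdot e$. The group $\Z^N\cdot e$ is discrete or dense. In either case there is a finite set $F\subset\Z^N$ such that each $k\in\Z^N$ with $|k\cdot e|\le M+\sqrt N$ admits $k^\pm\in F$ with
$$
0\le(k-k^-)\cdot e\le c\eps,\qquad0\le(k^+-k)\cdot e\le c\eps.
$$
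Take $Z=[0,1]^N+F$, and write a point of the slab as $x=y+k$ with $y\in[0,1]^N$. By~\eqref{eq:local} and~\eqref{eq:puls},
$$
u_n(x,0)\le u_n(y+k^-,0)\le V(y+k^-,\eps)\le V(x,2\eps).
$$
In the same way $k^+$ gives $u_n(x,0)\ge V(x,-2\eps)$.

\emph{Step 3.} For $M$ and $n$ large, $u_n(\cdot,0)$ and $V(\cdot,\pm2\eps)$ vanish for $x\cdot e\ge M$ and exceed $1-\eps/2$ for $x\cdot e\le-M$. Hence, for some $n$,
$$
(1-\eps)V(\cdot,-2\eps)\le u_n(\cdot,0)\le(1+\eps)V(\cdot,2\eps)\quad\text{in }\R^N.
$$
Apply Lemma~\ref{lem:barrier} to $V$ and recall that $\Theta_{k_n}V=V$. For all $t\ge k_n\cdot e/c$ we obtain
$$
(1-\eps)V(x,t-C\eps)\le u(x,t)\le(1+\eps)V(x,t+C\eps),
$$
with $C$ independent of $\eps$. Since $V$ is uniformly continuous, both claims follow.
\end{proof}

\section{Propagation from arbitrary sets. Random media}\label{sec:general}

It remains to compare $T=T_S$ with $\overline T=\overline T_S$. The function $H$ is Lipschitz, coercive and positively homogeneous of degree one. By Perron's method~\cite{CIL}, $\overline T$ is a viscosity subsolution of $H(\nabla w)=1$ in $\R^N$ and a supersolution in $\{d_S>0\}$. It is $C$-Lipschitz, with $0\le\overline T\le Cd_S$. For a constant $M$ we write $w\wedge M=\min\{w,M\}$. The function $\overline T\wedge M$ is also a subsolution: it is a uniform limit of functions $\chi(\overline T)$ with $\chi$ smooth and $0<\chi'\le1$, and these are subsolutions by homogeneity.

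We first show that $T$ solves the same equation approximately at scale $r$.

\begin{Lemma}\label{lem:cons}
Let $r,\beta\ge1$, $R=L(1+r)$, $M>0$ and $q\in\R^N$. Assume that $|T_{e,x_0-re}(x_0)-r/c^*(e)|\le\beta$ for all $e$.
\begin{itemize}
\item[\rm(i)] If $T(x)\wedge M\le T(x_0)\wedge M+q\cdot(x-x_0)+\beta$ in $B_R(x_0)$, then $H(q)\le1+C\beta/r$.
\item[\rm(ii)] If $T(x)\ge T(x_0)+q\cdot(x-x_0)-\beta$ in $B_R(x_0)$ and $T(x_0)\ge r|q|+2\beta$, then $H(q)\ge1-C\beta/r$.
\end{itemize}
\end{Lemma}

\begin{proof}
Write $q=|q|e$ with $|e|=1$, and let $\Pi=\Pi_{e,x_0-re}$.

(i) We may assume $r|q|>\beta$. Then $s=T(x_0)\wedge M-r|q|+\beta<M$, so $\Pi\cap B_R(x_0)\subset E:=\{T\le s\}$. In particular $s\ge0$. By Proposition~\ref{prop:T}(b) and~(c),
$$
r|q|-\beta\le T(x_0)-s\le T_E(x_0)+C\le T_\Pi(x_0)+C\le r/c^*(e)+\beta+C.
$$

(ii) Let $s=T(x_0)-r|q|-2\beta\ge0$ and $E=\{T\le s\}$. Then $E\cap B_R(x_0)\subset\Pi$, and the same two properties give
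$$
r/c^*(e)-\beta\le T_\Pi(x_0)\le T_E(x_0)+C\le r|q|+2\beta+C.
$$
In both cases we finish by multiplying by $c^*(e)/r$.
\end{proof}

We now double the variables, as in error estimates for monotone schemes~\cite{CL}.

\begin{Proposition}\label{prop:double}
Let $1\le r\le n$ and $\omega\ge1$. Assume that $|T_{e,x-re}(x)-r/c^*(e)|\le\omega$ for all $e$ and all $|x|\le n^2$. If $|x_*|\le n$ and $d_S(x_*)\le n$, then
$$
|T_S(x_*)-\overline T_S(x_*)|\le C\alpha n,\qquad\alpha=\sqrt{r/n}+\omega/r.
$$
\end{Proposition}

\begin{proof}
Let $M=Cn$ bound $T(x_*)$ and $\overline T(x_*)$. Put $\rho=\sqrt{nr}\le\alpha n$ and $\eps=C_*\alpha$, with $C_*\ge1$ chosen below. We may assume that $n$ is large and $\eps\le1/2$, since otherwise the claim is trivial. By~\eqref{eq:lip}, the function $\hat T(x)=\inf_y\{T(y)+C|x-y|\}$ is nonnegative and $C$-Lipschitz, and $T-C\le\hat T\le T$. Define
\begin{gather*}
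P(x,y)=\frac{|x-y|^2}{2\rho}+\alpha\langle y-x_*\rangle,\\
\Psi_1=(1-\eps)(\hat T(x)\wedge M)-\overline T(y)-P,\qquad\Psi_2=(1-\eps)(\overline T(y)\wedge M)-\hat T(x)-P.
\end{gather*}
Each $\Psi_i$ attains its maximum at some $(x_0,y_0)$. Comparing with $(y_0,y_0)$ gives $|x_0-y_0|\le C\rho$. Comparing with $(x_*,x_*)$ gives $|y_0-x_*|\le Cn/\alpha\le Cn^{3/2}$. Hence $|x_0|\le n^2$. We will use Lemma~\ref{lem:cons} with $\beta=C(\omega+r^2/\rho)=C\alpha r$. This value absorbs both $T-\hat T$ and the quadratic remainder of $P(\cdot,y_0)$ in $B_R(x_0)$.

Consider $\Psi_1$ and let $q=(x_0-y_0)/\rho$. Maximality in $x$ and Lemma~\ref{lem:cons}(i), with slope $q/(1-\eps)$, give $H(q)\le(1-\eps)(1+C\alpha)$. If $d_S(y_0)>0$, maximality in $y$ gives $H(q)\ge1-C\alpha$. These constants do not depend on $C_*$, so the two bounds are incompatible for $C_*$ large. Thus $d_S(y_0)=0$, and
$$
\Psi_1(x_*,x_*)\le\Psi_1(x_0,y_0)\le T(x_0)\le C\rho.
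$$
This proves $T(x_*)-\overline T(x_*)\le C\alpha n$.

Consider $\Psi_2$ and let $q=(y_0-x_0)/\rho$. Maximality in $y$ gives $H(q)\le1-\eps+C\alpha$. If $T(x_0)\ge r|q|+2\beta$, maximality in $x$ and Lemma~\ref{lem:cons}(ii) give $H(q)\ge1-C\alpha$, which is again impossible. So $T(x_0)\le Cr\le C\rho$, and $d_S(y_0)\le C\rho$ by~\eqref{eq:lip}. Hence $\Psi_2(x_*,x_*)\le\overline T(y_0)\le C\rho$, which gives the opposite bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By Proposition~\ref{prop:T}(d) it is enough to bound $|T_S(x)-\overline T_S(x)|$. We work on the event of Proposition~\ref{prop:half} with $2n^2$ in place of $n$, which does not depend on $S$. There Proposition~\ref{prop:double} applies with $r=\sqrt{n\log n}$ and $\omega=C_b\sqrt{r\log n}$, and $\alpha n\le C_bn^{3/4}(\log n)^{1/4}$. In the periodic case we take $r=n^{1/3}$ and $\omega=C$, and get $\alpha n\le Cn^{2/3}$.

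For $S=\Pi_{e,z}$ the function $\overline T_S$ depends only on $x\cdot e$, so it equals $((x-z)\cdot e)_+/c^*(e)$. If $x\in S$ both arrival times vanish. Otherwise we take for $z$ the point of $S$ nearest to $x$, and use Proposition~\ref{prop:half} directly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $b=2$. By the Borel--Cantelli lemma, almost surely the conclusion of Theorem~\ref{thm:random} holds for all large integers $n$.

(i) The datum is adapted to $\{0\}$. We have $\overline T_{\{0\}}(x)=\max_e x\cdot e/c^*(e)$. Indeed, the right-hand side is a supremum of linear subsolutions. It is also the support function of $\{H\le1\}$, and any subsolution has its gradient in this set almost everywhere. Thus $\{\overline T_{\{0\}}\le t\}=t\mathcal W$. Apply the theorem with $n$ equal to the integer part of a large multiple of $t$, and use finite speed of propagation for $|x|>n$.

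(ii) The function $u^\eps(\eps x,\eps t)$ solves~\eqref{eq:main}. For small $\eta>0$ let $G^\eta=\{u_0\ge2\eta\}$. For small $\eps$, the datum $u_0(\eps\,\cdot)$ lies between $\eta1_{(G^\eta/\eps)_1}$ and $1_{(G/\eps)_1}$. These are adapted to $G^\eta/\eps$ and $G/\eps$, with $\varrho$ independent of $\eps$. Apply the theorem to both, with $n$ of order $1/\eps$, noting that $\eps\overline T_{S/\eps}(x/\eps)=\overline T_S(x)$ and $\eps\mathcal E_n\to0$. Finally, the Lipschitz bound and the maximality of $\overline T_G$ give
$$
0\le\overline T_{G^\eta}-\overline T_G\le C\sup_Gd_{G^\eta},
$$
and the right-hand side tends to $0$ as $\eta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} Alfaro, M.; Giletti, T. \emph{Asymptotic analysis of a monostable equation in periodic media.} Tamkang J. Math. 47 (2016), 1--26.

\bibitem{AC} Armstrong, S.; Cardaliaguet, P. \emph{Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions.} J. Eur. Math. Soc. 20 (2018), 797--864.

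\bibitem{BH1} Berestycki, H.; Hamel, F. \emph{Front propagation in periodic excitable media.} Comm. Pure Appl. Math. 55 (2002), 949--1032.

\bibitem{BH2} Berestycki, H.; Hamel, F. \emph{Generalized transition waves and their properties.} Comm. Pure Appl. Math. 65 (2012), 592--648.

\bibitem{Biro} Bir\'o, Z. \emph{Stability of travelling waves for degenerate reaction-diffusion equations of KPP-type.} Adv. Nonlinear Stud. 2 (2002), 357--371.

\bibitem{CF} Caffarelli, L.\,A.; Friedman, A. \emph{Regularity of the free boundary of a gas flow in an $n$-dimensional porous medium.} Indiana Univ. Math. J. 29 (1980), 361--391.

\bibitem{CIL} Crandall, M.\,G.; Ishii, H.; Lions, P.-L. \emph{User's guide to viscosity solutions of second order partial differential equations.} Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{CL} Crandall, M.\,G.; Lions, P.-L. \emph{Two approximations of solutions of Hamilton--Jacobi equations.} Math. Comp. 43 (1984), 1--19.

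\bibitem{DiB} DiBenedetto, E.; Friedman, A. \emph{H\"older estimates for nonlinear degenerate parabolic systems.} J. Reine Angew. Math. 357 (1985), 1--22.

\bibitem{DGQ} Du, Y.; G\'arriz, A.; Quir\'os, F. \emph{Travelling-wave behaviour in doubly nonlinear reaction-diffusion equations.} arXiv:2009.12959.

\bibitem{DQZ} Du, Y.; Quir\'os, F.; Zhou, M. \emph{Logarithmic corrections in Fisher-KPP type porous medium equations.} J. Math. Pures Appl. 136 (2020), 415--455.

\bibitem{Garriz} G\'arriz, A. \emph{Propagation of solutions of the Porous Medium Equation with reaction and their travelling wave behaviour.} Nonlinear Anal. 195 (2020), 111736; arXiv:1805.10955.

\bibitem{GF} G\"artner, J.; Freidlin, M.\,I. \emph{On the propagation of concentration waves in periodic and random media.} Soviet Math. Dokl. 20 (1979), 1282--1286.

\bibitem{GM} Gurtin, M.\,E.; MacCamy, R.\,C. \emph{On the diffusion of biological populations.} Math. Biosci. 33 (1977), 35--49.

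\bibitem{Kesten} Kesten, H. \emph{On the speed of convergence in first-passage percolation.} Ann. Appl. Probab. 3 (1993), 296--338.

\bibitem{LZ} Lin, J.; Zlato\v s, A. \emph{Stochastic homogenization for reaction-diffusion equations.} Arch. Ration. Mech. Anal. 232 (2019), 813--871.

\bibitem{LS} Lions, P.-L.; Souganidis, P.\,E. \emph{Homogenization of ``viscous'' Hamilton--Jacobi equations in stationary ergodic media.} Comm. Partial Differential Equations 30 (2005), 335--375.

\bibitem{Lou} Lou, B. \emph{Traveling sharp waves of porous media equations in spatially periodic environment.} arXiv:2402.13269.

\bibitem{LouLu} Lou, B.; Lu, J. \emph{Fife-McLeod's theorem for spatially periodic degenerate diffusion equations.} arXiv:2502.15862.

\bibitem{PV} Porzio, M.\,M.; Vespri, V. \emph{H\"older estimates for local solutions of some doubly nonlinear degenerate parabolic equations.} J. Differential Equations 103 (1993), 146--178.

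\bibitem{Sacks} Sacks, P.\,E. \emph{The initial and boundary value problem for a class of degenerate parabolic equations.} Comm. Partial Differential Equations 8 (1983), 693--733.

\bibitem{Vazquez} V\'azquez, J.\,L. \emph{The Porous Medium Equation. Mathematical Theory.} Oxford University Press, 2007.

\bibitem{Weinberger} Weinberger, H.\,F. \emph{On spreading speeds and traveling waves for growth and migration models in a periodic habitat.} J. Math. Biol. 45 (2002), 511--548.

\bibitem{ZZ1} Zhang, Y.\,P.; Zlato\v s, A. \emph{Long time dynamics for combustion in random media.} arXiv:2008.02391.

\bibitem{ZZ2} Zhang, Y.\,P.; Zlato\v s, A. \emph{Quantitative homogenization for combustion in random media.} arXiv:2107.12174.

\bibitem{Zlatos} Zlato\v s, A. \emph{Propagation of reactions in inhomogeneous media.} Comm. Pure Appl. Math. 70 (2017), 884--949.

\end{thebibliography}
\end{document}
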